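\documentclass[12pt, reqno]{amsart}
\usepackage{geometry}
\usepackage{amssymb,mathrsfs,lmodern}
\usepackage[shortlabels]{enumitem}
\setenumerate[0]{label={\rm (\roman*)}, leftmargin=*}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\SL}{SL}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Free boundary actions without $C^*$-simplicity]{Free boundary actions\\ without $C^*$-simplicity}
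\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Kalantar and Kennedy, a discrete group is $C^*$-simple if and only if it acts freely on its Furstenberg boundary. We show that this criterion fails for locally compact groups: there is a compactly generated, abstractly simple, totally disconnected group that acts freely on its Furstenberg boundary and is not $C^*$-simple. The same construction, with other parameters, produces non-discrete compactly generated simple groups that are $C^*$-simple. Our groups act on right-angled buildings of infinite thickness. They are obtained from lattice envelopes of graph products, of the kind studied by Caprace and De Medts, by enlarging the local action at finitely many walls.
\end{abstract}

\maketitle

\begin{flushright}
\begin{minipage}[t]{0.62\linewidth}\itshape\small
``Well! I've often seen a cat without a grin,'' thought Alice; ``but a grin without a cat!''
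\vspace{2mm}

\hfill\upshape Lewis Carroll, \emph{Alice's Adventures in Wonderland}, 1865.
\end{minipage}
\end{flushright}

\section{Introduction}

A locally compact group $G$ is called \textbf{$C^*$-simple} if its reduced $C^*$-algebra $C^*_r(G)$ is simple. Equivalently, every non-zero unitary representation weakly contained in the regular representation $\lambda_G$ is weakly equivalent to $\lambda_G$. For discrete groups, this property has a dynamical description. The \textbf{Furstenberg boundary} of $G$ is the universal minimal strongly proximal compact $G$-space, and Kalantar--Kennedy \cite{KK17} proved that a discrete group is $C^*$-simple if and only if it acts freely on that space (see also \cite{BKKO}). Kennedy \cite{Ken20} showed that this happens exactly when no amenable subgroup is \textbf{confined}, that is, when every amenable subgroup has conjugates converging to the trivial subgroup in the Chabauty topology.

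The problem of extending these results to locally compact groups is discussed by Caprace--Monod \cite{CM18} and by Caprace--Le Boudec--Matte Bon \cite{CLM22}. Part of the theory does extend: it is shown in \cite{CLM22} that the boundary action is free if and only if no relatively amenable closed subgroup is confined, and that the Neretin groups have this property. To our knowledge, it has remained open whether freeness implies $C^*$-simplicity.

This paper has two aims. The first is to show that it does not. We write $\mathscr S$ for the class of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups.

\begin{thmintro}\label{thm:A}
There is an abstractly simple group $G \in \mathscr S$ that acts freely on its Furstenberg boundary and is not $C^*$-simple.
\end{thmintro}

No amenable closed subgroup of this group is confined, so Kennedy's criterion fails as well.

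The second aim is to find $C^*$-simple groups in $\mathscr S$. The existence of non-discrete $C^*$-simple groups was asked by de la Harpe \cite{Har07} and established by Suzuki \cite{Suz17}, who later proved that every totally disconnected locally compact group is an open subgroup of a $C^*$-simple group \cite{Suz22}. Compactly generated examples arise as completions of generalized Baumslag--Solitar groups, by work of Raum \cite{Rau19} and Mukohara \cite{Muk}. We are not aware of an earlier example in $\mathscr S$.

Our examples are built on graph products. Let $\Gamma$ be a finite simplicial graph that is \textbf{irreducible}, meaning that its complement is connected, and that has at least two vertices. Given a group $X$, we write $G_\Gamma(X)$ for the graph product over $\Gamma$ of copies of $X$. If $X$ is free abelian, this is a right-angled Artin group.

\begin{thmintro}\label{thm:B}
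For every such graph $\Gamma$, there is an abstractly simple, $C^*$-simple group $G \in \mathscr S$ with an open subgroup in which the right-angled Artin group $G_\Gamma(\Z^4)$ is a cocompact lattice.
\end{thmintro}

Part of our construction parallels one of Caprace--De Medts \cite{CDM}. They view a right-angled Artin group as the automorphism group of its building with prescribed local action $\Z$, and replace $\Z$ by the infinite dihedral group $\Z \rtimes \{\pm 1\}$. Although the building has infinite thickness, the result is a locally compact group. It contains the Artin group as a lattice, and its chamber stabilizers generate a simple group. Universal groups with prescribed local actions go back to Burger--Mozes \cite{BM00} and Smith \cite{Smi17} for trees, and to \cite{DMSS, BDM21} for right-angled buildings.

We enlarge the local action in two steps. Let $X$ be an infinite finitely generated group, let $S \leq \Aut(X)$ be finitely generated, and let $A \leq S$ be a non-trivial finite subgroup. Replacing $X$ by $X \rtimes A$ at every wall gives a lattice envelope $\cU(A)$ of $G_\Gamma(X)$, as above. We then allow the local action to lie in $X \rtimes S$ at finitely many walls, and call the resulting group $G_\Gamma(X, A, S)$. This second step is due to Le Boudec \cite{LB16} for trees and to Bossaert--De Medts \cite{BDM23} for buildings. Le Boudec \cite{LB17} used it to construct discrete groups with trivial amenable radical that are not $C^*$-simple.

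\begin{thmintro}\label{thm:C}
The group $G = G_\Gamma(X,A,S)$ is a non-discrete, compactly generated, totally disconnected locally compact group containing $\cU(A)$ as an open subgroup. Moreover, the following assertions hold.
\begin{enumerate}
\item If $S$ is perfect and the elements $x^{-1}s(x)$, with $x \in X$ and $s \in S$, generate $X$, then $G$ is abstractly simple.
\item If $S$ is non-amenable, then $G$ acts freely on its Furstenberg boundary.
\item If the normalizer $N_S(A)$ is non-amenable, then $G$ is $C^*$-simple.
\item Suppose that there are a locally finite group $B$ with $A \leq B \lneq S$, and a unitary character $\chi$ of $B$, such that $\chi$ is trivial on $A$ but non-trivial on $B \cap s^{-1}As$ for every $s \in S \setminus B$. Then $G$ is not $C^*$-simple.
\end{enumerate}
\end{thmintro}

Theorem~\ref{thm:A} follows because the hypotheses of (i), (ii) and (iv) hold together for the commutator subgroup of a suitable lamplighter group. Theorem~\ref{thm:B} is the case $X = \Z^4$, $S = \SL_4(\Z)$ and $A = \{\pm 1\}$. The choice of parameters is flexible enough to give the following.

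\begin{corintro}\label{cor:D}
Every finitely generated group embeds as a discrete subgroup in a group as in Theorem~\ref{thm:A}, and also in an abstractly simple, $C^*$-simple group in $\mathscr S$.
\end{corintro}

Let us indicate why (ii) and (iv) are compatible. The pair $(B,\chi)$ gives rise to an amenable open subgroup $H \leq G$ and a character of $H$. By (ii), conjugation can make $H$ disappear in the Chabauty topology. To do so one must modify the local action at walls lying further and further out. At the outermost modified wall, a new element of the compact open subgroup then appears on which the character is non-trivial. These elements tend to the identity, so the Chabauty topology does not record them, but each of them prevents the existence of a fixed vector. There is no such phenomenon in a discrete group.

The argument for (ii) adapts the commutator method of Le Boudec--Matte Bon \cite{LMB18}. The argument for (iii) is a form of Powers averaging \cite{Pow75}, carried out in normalizers of compact open subgroups, which also play the main role in \cite{Suz17}. The use of an outermost wall in (iv) is reminiscent of Ol'shanskii's cuspidal representations of tree groups \cite{Ols77}. We do not decide whether $C^*$-simplicity implies freeness of the boundary action, and our methods do not apply to the Neretin groups.

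\section{Universal groups with affine local actions}

Throughout the paper, $\Gamma$ is an irreducible finite graph whose vertex set $I$ has at least two elements, and $X$ is an infinite finitely generated group.

\subsection{Walls and wings}

Let $X_i$, for $i \in I$, be the vertex groups of $G_\Gamma(X)$. The set $\cB = G_\Gamma(X)$ is the set of \textbf{chambers} of a right-angled building, whose \textbf{$i$-panels} are the cosets $cX_i$. The identity element is the base chamber $c_0$. A \textbf{gallery} is a sequence of chambers in which consecutive terms lie in a common panel. An \textbf{automorphism} of $\cB$ is a permutation that permutes the $i$-panels for each $i$. Left multiplications by elements of $G_\Gamma(X)$ are automorphisms, which we call \textbf{translations}.

A \textbf{wall} $w$ of type $i$ is the set of all $i$-panels contained in a given left coset $\cT_w$ of the subgroup generated by $X_i$ and the $X_j$ with $j$ adjacent to $i$. (The set $\cT_w$ is a tree-wall in the language of \cite{CDM}.) We say that $w$ \textbf{passes through} the chambers of $\cT_w$. Exactly one wall of each type passes through a given chamber. Two chambers lie in the same \textbf{wing} of $w$ if they are joined by a gallery that uses no panel of $w$; otherwise $w$ \textbf{separates} them.

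Let $Y_i$ be the set of elements of $G_\Gamma(X)$ having no reduced expression that begins with a syllable from $X_i$. By the normal form theorem for graph products, each chamber is uniquely of the form $xu$ with $x \in X_i$ and $u \in Y_i$, and the wings of the $i$-wall through $c_0$ are the sets $xY_i$. This gives the following standard facts; see \cite[\S3]{Cap14} for more on wings.
\begin{itemize}
\item[(W1)] A panel of $w$ meets each wing of $w$ in exactly one chamber. Every other panel is contained in a single wing of $w$.
\item[(W2)] Distinct chambers $c$ and $c'$ are separated by some wall passing through $c$.
\end{itemize}

We say that a wall $w'$ \textbf{crosses} a wall $w \neq w'$ if $\cT_{w'}$ contains a panel of $w$.

\begin{lem}\label{lem:walls}
Let $w \neq w'$ be walls.
\begin{enumerate}
\item If $w'$ crosses $w$, then their types are distinct and adjacent, $w$ crosses $w'$, and every wing of $w$ contains a panel of $w'$.
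\item Otherwise, $\cT_{w'}$ lies in a single wing $z$ of $w$, and $\cT_w$ lies in a single wing $z'$ of $w'$. All wings of $w'$ other than $z'$ are contained in $z$, and all wings of $w$ other than $z$ are contained in $z'$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $i$ and $j$ be the types of $w$ and $w'$, and let $cX_i \subseteq \cT_{w'}$ be a panel of $w$. We have $i \neq j$ because $w \neq w'$, so $i$ is adjacent to $j$. The panels $cxX_j$, with $x \in X_i$, belong to $w'$ and lie in $\cT_w$. There is one in each wing of $w$.

(ii) Any two chambers of $\cT_{w'}$ are joined by a gallery whose panels lie in $\cT_{w'}$, and hence do not belong to $w$. This gives $z$, and $z'$ is obtained by symmetry. A wing $y' \neq z'$ of $w'$ contains no panel of $w$, so it lies in a single wing of $w$. That wing is $z$, since $y'$ meets $\cT_{w'}$. The last assertion is symmetric.
\end{proof}

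For a wall $w$, we denote by $y_w$ the wing containing $c_0$, and we put
$$U_w = \cB \setminus y_w.$$

\subsection{Local actions}

Let $\kappa_i \colon G_\Gamma(X) \to X_i = X$ be the retraction that kills $X_j$ for $j \neq i$. These maps form a legal colouring \cite[Lemma~3.2]{CDM}. If $y$ is a wing of an $i$-wall $w$, then $\kappa_i$ is constant on $y \cap \cT_w$, and this labels the wings of $w$ bijectively by $X$. An automorphism $g$ maps the wings of $w$ to those of $gw$, and thus defines a permutation $\sigma(g,w) \in \Sym(X)$. This is the \textbf{local action} of $g$ at $w$, and it can be read off from any one panel of $w$. In particular:
\begin{itemize}
\item[(W3)] If $g$ fixes a panel of $w$ pointwise, or if $g$ fixes $U_w$ pointwise, then $g$ stabilizes $w$ and each of its wings.
\end{itemize}
Indeed, $U_w$ contains all but one of the chambers of each panel of $w$.

Given $R \leq \Aut(X)$, let $X \rtimes R$ act on $X$ by the affine maps $x \mapsto x_0\, r(x)$. The \textbf{universal group} $\cU(R)$ consists of the automorphisms of $\cB$ all of whose local actions lie in $X \rtimes R$. For $g \in \cU(R)$, let $\rho(g,w) \in R$ be the linear part of $\sigma(g,w)$. Then
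\begin{equation}\label{eq:cocycle}
\rho(gh,w) = \rho(g,hw)\,\rho(h,w).
\end{equation}
We use two results of Caprace--De Medts.

\begin{thm}[{\cite[Proposition~3.3 and Theorem~3.9]{CDM}}]\label{thm:CDM}
\leavevmode
\begin{enumerate}
\item The group $\cU(\{1\})$ is the group $G_\Gamma(X)$ of translations.
\item If $R \neq \{1\}$, then every non-trivial normal subgroup of $\cU(R)$ contains all chamber stabilizers of $\cU(R)$.
\end{enumerate}
\end{thm}

By (i) and \eqref{eq:cocycle}, an element $g \in \cU(R)$ is determined by the function $\rho(g, \cdot)$ together with the image of one chamber.

\begin{lem}\label{lem:compact}
Let $R$ be finite. Then the stabilizer $\cU(R)_{c_0}$ has finite orbits on chambers and on walls. It is compact for the topology of pointwise convergence, and $G_\Gamma(X)$ is a cocompact lattice in the locally compact group $\cU(R)$.
\end{lem}
\begin{proof}
The stabilizer of a chamber acts on each panel through that chamber via a point stabilizer of $X \rtimes R$, which is finite. By induction along galleries, $\cU(R)_{c_0}$ has finite orbits on chambers. The same holds for walls, since finitely many walls pass through each chamber. The group $X \rtimes R$ is discrete in $\Sym(X)$, so $\cU(R)$ is closed in $\Sym(\cB)$, and $\cU(R)_{c_0}$ is compact. Finally, $G_\Gamma(X)$ acts simply transitively on $\cB$.
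\end{proof}

\subsection{Rotations}

\begin{lem}\label{lem:rotation}
Let $y$ be a wing of a wall $w$, and let $s \in \Aut(X)$. There is a unique element $r = r_{w,y}(s)$ of $\cU(\Aut(X))$ that fixes $y$ pointwise and satisfies
$$\rho(r,w) = s \qquad \text{and} \qquad \rho(r,w') = 1 \ \text{ for all } w' \neq w.$$
It stabilizes $w$, the map $s \mapsto r_{w,y}(s)$ is a homomorphism, and $h\, r_{w,y}(s) h^{-1} = r_{hw,hy}(s)$ for every translation $h$.
\end{lem}
\begin{proof}
Uniqueness and the last formula follow from the remark after Theorem~\ref{thm:CDM}. For existence we may therefore assume that $w$ is the $i$-wall through $c_0$ and that $y = Y_i$. Put
\begin{equation}\label{eq:rotation}
r(xu) = s(x)u \qquad (x \in X_i,\ u \in Y_i).
\end{equation}
On the wing $xY_i$, this permutation agrees with the translation by $s(x)x^{-1}$. By (W1), it thus maps each panel not in $w$ onto a panel of the same type, with local action in $X$. A panel of $w$ has the form $X_i u$ with $u \in Y_i$ and $\kappa_i(u) = 1$. It is stabilized by $r$, with local action $s$. The homomorphism property is clear from \eqref{eq:rotation}.
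\end{proof}

We call these elements \textbf{rotations}, and we abbreviate $r_w = r_{w,y_w}$. Thus $r_w(s)$ is supported in $U_w$. We say that an automorphism $g$ \textbf{displaces} a set $U \subseteq \cB$ if $gU \cap U = \varnothing$.

\begin{lem}\label{lem:displace}
Let $g \in \cU(\Aut(X))$ and let $v$ be a wall. Either $g$ stabilizes $v$ and each of its wings, or $g$ displaces infinitely many wings of $v$.
\end{lem}
\begin{proof}
Suppose that $gv \neq v$. These walls have the same type, so they do not cross. By Lemma~\ref{lem:walls}(ii), all wings of $v$ but one are disjoint from all wings of $gv$ but one. Hence $g$ displaces all but at most two wings of $v$.

Suppose that $gv = v$ and that $\sigma(g,v) \neq 1$. The fixed set of a non-trivial affine map of $X$ is empty or is a coset of a proper subgroup. As $X$ is infinite, its complement is infinite.
\end{proof}

\section{Restricted universal groups}

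From now on, $S \leq \Aut(X)$ is finitely generated and $A \leq S$ is finite and non-trivial. For $g \in \cU(S)$, let
$$\Sigma(g) = \{ w \mid \rho(g,w) \notin A \}$$
be the set of \textbf{singular walls} of $g$. By \eqref{eq:cocycle}, the set
$$G = G_\Gamma(X,A,S) = \{ g \in \cU(S) \mid \Sigma(g) \text{ is finite}\}$$
is a group. It contains $\cU(A)$ and all rotations $r_{w,y}(s)$ with $s \in S$. We put $K = \cU(A)_{c_0}$.

\subsection{Topology and compact generation}

Since $A$ is finite, some finite subset of $X$ has trivial pointwise stabilizer in $X \rtimes A$. Hence, for each wall $w$, the elements of $K$ that stabilize every wing of $w$ form an open subgroup of $K$.

\begin{prop}\label{prop:topology}
There is a unique group topology on $G$ for which $K$, with the topology of pointwise convergence, is an open subgroup. With this topology:
\begin{enumerate}
\item $G$ is totally disconnected, locally compact and non-discrete.
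\item For each wall $w$, the stabilizer $G_w$ is open, and $\rho(\cdot,w) \colon G_w \to S$ is a surjective homomorphism with open kernel.
\item For each compact set $C \subseteq G$, the set $\Sigma(C) = \bigcup_{g \in C} \Sigma(g)$ is finite.
\item $G$ is generated by $K$, the translations and the rotations, and it is compactly generated.
\end{enumerate}
\end{prop}
\begin{proof}
Let $g \in G$, and let $\Phi$ be a finite set of chambers containing $c_0$. Let $L$ be the open subgroup of $K$ that fixes $g^{-1}\Phi$ pointwise and stabilizes every wing of every wall in $\Sigma(g)$. For $k \in L$, we have
$$\rho(gkg^{-1}, gw) = \rho(g,kw)\,\rho(k,w)\,\rho(g,w)^{-1}.$$
This equals $1$ if $w \in \Sigma(g)$. Otherwise $kw \notin \Sigma(g)$, and it belongs to $A$. So $gLg^{-1}$ lies in $K$ and fixes $\Phi$ pointwise. Thus every $G$-conjugate of an open subgroup of $K$ contains an open subgroup of $K$, which is the condition for the required topology to exist.

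The compact group $K$ is infinite, as it contains $r_w(a)$ for every wall $w$ and every $a \in A$. This gives (i). Assertion (ii) follows from the observation preceding the proposition and from Lemma~\ref{lem:rotation}. A compact set lies in finitely many cosets $gK$, and $\Sigma(gk) = k^{-1}\Sigma(g)$ for $k \in K$. Hence (iii) follows from Lemma~\ref{lem:compact}.

If $w \in \Sigma(g)$ and $s = \rho(g,w)$, then $g\, r_w(s)^{-1}$ has one singular wall fewer than $g$, by \eqref{eq:cocycle}. So $G$ is generated by $\cU(A) = G_\Gamma(X)K$ and the rotations. Each rotation is conjugate, by a translation, to some $r_w(s)$ with $w$ passing through $c_0$. There are finitely many such walls, and $X$ and $S$ are finitely generated. This proves (iv).
\end{proof}

\subsection{Small compact open subgroups}

For a finite set $V$ of walls, let $\cB_V$ be the set of chambers that can be reached from $c_0$ by a gallery all of whose panels belong to walls of $V$. We call $V$ \textbf{admissible} if it contains all walls through $c_0$, and if each wall of $V$ has a panel contained in $\cB_V$. Given finitely many walls and chambers, there is an admissible $V$ containing these walls and such that $\cB_V$ contains these chambers: it suffices to add the walls met by finitely many galleries starting at $c_0$.

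Let $V$ be admissible, and let $L_V$ be the pointwise stabilizer of $\cB_V$ in $\cU(A)$. By (W3) and induction along galleries, $L_V$ is also the group of elements of $K$ that stabilize every wing of every wall of $V$. Hence the groups $L_V$ are compact and open, and they form a basis of identity neighbourhoods in $G$.

A \textbf{frontier wall} of $V$ is a wall $w \notin V$ that passes through a chamber of $\cB_V$. Notice that $\cB_V \subseteq y_w$ for such a wall.

\begin{prop}\label{prop:frontier}
Let $V$ be admissible, and let $w \neq w'$ be frontier walls of $V$.
\begin{enumerate}
\item $L_V$ stabilizes $w$ and $U_w$.
\item $r_w(S)$ stabilizes $w'$ and each of its wings, and commutes with $r_{w'}(S)$.
\item If $s \in N_S(A)$, then $r_w(s)$ normalizes $L_V$.
\item Every $g \in G \setminus L_V$ with $\Sigma(g) \subseteq V$ displaces $U_u$ for some frontier wall $u$ of~$V$.
\end{enumerate}
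\end{prop}
\begin{proof}
(i) The group $L_V$ fixes $c_0$ and a chamber of $\cT_w$.

(ii) Some panel of $w'$ meets $\cB_V \subseteq y_w$. By (W1) it lies in $y_w$, so $r_w(S)$ fixes it pointwise, and (W3) applies. By \eqref{eq:cocycle}, the two products $r_w(s)r_{w'}(s')$ and $r_{w'}(s')r_w(s)$ have linear part $s$ at $w$, $s'$ at $w'$, and $1$ elsewhere. Both fix $c_0$, so they are equal.

(iii) Let $r = r_w(s)$ and $k \in L_V$. Since $r$ fixes $\cB_V$ pointwise, so does $rkr^{-1}$. As $k$ stabilizes $w$, we have
$$\rho(rkr^{-1}, w) = s\rho(k,w)s^{-1} \qquad \text{and} \qquad \rho(rkr^{-1}, ru) = \rho(k,u) \ \text{ for } u \neq w.$$
All these elements lie in $A$, so $rkr^{-1} \in L_V$. The same applies to $s^{-1}$.

(iv) Suppose that $g$ stabilizes every wall of $V$ and each of its wings. Then $g$ fixes $c_0$ by (W2). It also has no singular wall in $V$, and hence none at all. So $g \in L_V$, a contradiction. By Lemma~\ref{lem:displace}, there is thus a wall $v \in V$ of which $g$ displaces infinitely many wings.

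Let $P \subseteq \cB_V$ be a panel of $v$. Since $\Gamma$ is irreducible, there is a type $j$ that is distinct from the type of $v$ and not adjacent to it. For a wing $y$ of $v$, let $u_y$ be the $j$-wall through the chamber $P \cap y$. It does not cross $v$, so $\cT_{u_y} \subseteq y$. In particular the walls $u_y$ are pairwise distinct, and we can choose a wing $y$ displaced by $g$ such that $u = u_y$ is not in $V$. Then $u$ is a frontier wall, and $y_u$ contains $P$, hence $\cT_v$. Lemma~\ref{lem:walls}(ii) now gives $U_u \subseteq y$.
\end{proof}

\subsection{Simplicity}

\begin{thm}\label{thm:simple}
Suppose that $S$ is perfect and that $X$ is generated by the elements $x^{-1}s(x)$. Then $G$ is abstractly simple.
\end{thm}
\begin{proof}
Let $N$ be a normal subgroup containing an element $g \neq 1$. By Proposition~\ref{prop:frontier}(iv), applied to a large admissible set, $g$ displaces $U_w$ for some wall $w$. Let $i$ be its type, and let $j \neq i$ be a type not adjacent to $i$. If $w'$ is the $j$-wall through a chamber of $\cT_w \cap U_w$, then $U_{w'} \subseteq U_w$ by Lemma~\ref{lem:walls}(ii). Since the complement of $\Gamma$ is connected, it follows that for every type there is a wall $w$ of that type such that $g$ displaces $U_w$.

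For such a wall, let $a, b \in r_w(S)$. The element $ga^{-1}g^{-1}$ is supported in $gU_w$, so it commutes with $a$ and $b$. Writing $n = a\,ga^{-1}g^{-1} \in N$, we get $aba^{-1}b^{-1} = nbn^{-1}b^{-1} \in N$. As $S$ is perfect, $N$ contains $r_w(S)$. Conjugating by translations, we see that $N$ contains all rotations in $G$.

In particular $N \cap \cU(A)$ is non-trivial, so $K \leq N$ by Theorem~\ref{thm:CDM}(ii). Finally, the rotation \eqref{eq:rotation} conjugates the translation by $x \in X_i$ to the translation by $s(x)$. So $N$ contains all the elements $x^{-1}s(x)$ of $X_i$, and hence all translations. By Proposition~\ref{prop:topology}(iv), we have $N = G$.
\end{proof}

\section{The Furstenberg boundary}

A closed subgroup $H \leq G$ is confined if and only if there is a compact set $C \subseteq G \setminus\{1\}$ that meets every conjugate of $H$. Following \cite{CM14}, we call $H$ \textbf{relatively amenable} if it fixes a point in every non-empty convex compact $G$-space. Amenable closed subgroups are relatively amenable.

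\begin{thm}[Caprace--Le Boudec--Matte Bon \cite{CLM22}]\label{thm:CLM}
A totally disconnected locally compact group acts freely on its Furstenberg boundary if and only if none of its relatively amenable closed subgroups is confined.
\end{thm}

We will also use Kesten's criterion \cite{Kes59}, in the following form. If $R \leq S$ is non-amenable and $\delta > 0$, then there is a finitely supported probability measure $\mu$ on $R$ with $\|\lambda_S(\mu)\| < \delta$.

\begin{lem}\label{lem:rel-amen}
If $H \leq G$ is relatively amenable and $w$ is a wall, then the subgroup $Q = \rho(H \cap G_w, w)$ of $S$ is amenable.
\end{lem}
\begin{proof}
Let $\mathcal F$ be the space of bounded functions on $G$ on which $G$ acts norm-continuously by left translations. The means on $\mathcal F$ form a convex compact $G$-space, so there is an $H$-invariant mean $m$. Choose representatives $t$ for the right cosets of $G_w$. For $f \in \ell^\infty(S)$, put $\tilde f(ht) = f(\rho(h,w))$, where $h \in G_w$. This function is left invariant under the open kernel of $\rho(\cdot,w)$, so it belongs to $\mathcal F$. Then $f \mapsto m(\tilde f)$ is a $Q$-invariant mean on $S$, and hence $Q$ is amenable.
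\end{proof}

\begin{thm}\label{thm:free}
If $S$ is non-amenable, then no relatively amenable closed subgroup of $G$ is confined. Hence $G$ acts freely on its Furstenberg boundary.
\end{thm}
\begin{proof}
Suppose that $H$ is relatively amenable, and that the compact set $C \subseteq G \setminus \{1\}$ meets all its conjugates. Choose an admissible set $V \supseteq \Sigma(C)$ with $L_V \cap C = \varnothing$. The set $C$ meets finitely many left cosets of $L_V$. By Proposition~\ref{prop:frontier}(i) and (iv), there are distinct frontier walls $w_1, \dots, w_n$ such that, for each of these cosets, one of the sets $U_{w_j}$ is displaced by all its elements. Let
$$L' = \{k \in L_V \mid \rho(k,w_j) = 1 \text{ for all } j\},$$
and let $C_1, \dots, C_m$ be the left cosets of this open subgroup that meet $C$.

Choose $\mu$ on $S$ with $\|\lambda_S(\mu)\| < 1/m$. Consider the random element
$$d = r_{w_1}(s_1) \cdots r_{w_n}(s_n),$$
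where $s_1, \dots, s_n$ are independent with law $\mu$. The factors commute, by Proposition~\ref{prop:frontier}(ii). For each value of $d$, pick $g_d \in C$ with $d g_d d^{-1} \in H$. For some $l$, the event $g_d \in C_l$ has probability at least $1/m$. Let $w = w_j$ be a wall such that every element of $C_l$ displaces $U_w$. Conditioning on the variables other than $s_j$, we find a value $d'$ of the product of the other factors, and a set $F \subseteq S$ with $\mu(F) \geq 1/m$, such that $g_d \in C_l$ whenever $d = r_w(s)d'$ with $s \in F$.

Let $s, t \in F$, and put $d = r_w(s)d'$ and $e = r_w(t)d'$. Then $H$ contains
$$h = (e g_e e^{-1})^{-1}(d g_d d^{-1}) = e\, g_e^{-1}\, r_w(t^{-1}s)\, g_d\, d^{-1}.$$
The element $g_d d^{-1}$ maps $U_w$ into $y_w$, where $r_w(t^{-1}s)$ acts trivially. So $h$ agrees on $U_w$ with $e\, (g_e^{-1}g_d)\, d^{-1}$. Since $g_e^{-1}g_d \in L'$, the latter element stabilizes $w$ and has linear part $ts^{-1}$ there. By (W3), the same is true of $h$.

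Thus $F \subseteq Qs$, where $Q = \rho(H \cap G_w, w)$. By Lemma~\ref{lem:rel-amen}, the group $Q$ is amenable, so $\lambda_{S/Q}$ is weakly contained in $\lambda_S$. We obtain
$$\frac 1m \leq \mu(Qs) = \langle \lambda_{S/Q}(\mu)\,\delta_{s^{-1}Q}, \delta_Q\rangle \leq \|\lambda_S(\mu)\| < \frac 1m,$$
which is absurd. The last assertion follows from Theorem~\ref{thm:CLM}.
\end{proof}

\section{The reduced \texorpdfstring{$C^*$}{C*}-algebra}

We refer to \cite[Appendices~F and~G]{BHV} for weak containment, which we denote by~$\prec$. If $\pi \prec \lambda_G$, then $\|\pi(\nu)\| \leq \|\lambda_G(\nu)\|$ for every bounded measure $\nu$ on $G$. For a compact open subgroup $L$, let $p_L$ be its Haar probability measure. Thus $\pi(p_L)$ is the orthogonal projection onto the $L$-fixed vectors.

\subsection{A sufficient condition for \texorpdfstring{$C^*$}{C*}-simplicity}

\begin{lem}\label{lem:average}
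Let $g \in G$ displace $U_w$, and let $\mu$ be a finitely supported probability measure on $S$. Then
$$\Big\| \sum_{s \in S} \mu(s)\, \lambda_G\big(r_w(s)\, g\, r_w(s)^{-1}\big) \Big\| \leq \|\lambda_S(\mu)\|.$$
\end{lem}
\begin{proof}
Put $h_s = r_w(s)\, g\, r_w(s)^{-1} g^{-1}$. It suffices to bound the norm of $T = \sum_s \mu(s)\lambda_G(h_s)$. The element $g\, r_w(s)^{-1}g^{-1}$ is supported in $gU_w$, so it fixes $U_w$ pointwise. By (W3), we have $h_s \in G_w$ and $\rho(h_s,w) = s$.

The rest is Herz's majorization principle. Let $N$ be the kernel of $\rho(\cdot,w) \colon G_w \to S$. The group $S = G_w/N$ acts freely on the set $N \backslash G$ by left multiplication, so its representation $\tau$ on $\ell^2(N\backslash G)$ is a multiple of $\lambda_S$. For $f \in L^2(G)$, define $\bar f \in \ell^2(N \backslash G)$ by $\bar f(Nx) = \|f|_{Nx}\|_2$. Then $\|\bar f\| = \|f\|$, and the triangle inequality gives $\overline{Tf} \leq \tau(\mu)\bar f$ pointwise. Hence $\|Tf\| \leq \|\lambda_S(\mu)\|\,\|f\|$.
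\end{proof}

\begin{thm}\label{thm:Csimple}
If $N_S(A)$ is non-amenable, then $G$ is $C^*$-simple.
\end{thm}
\begin{proof}
Let $\pi \prec \lambda_G$ be a non-zero representation, and let $M$ be a compact open subgroup. We will show that the indicator function $1_M$ is a limit, uniformly on compact sets, of finite sums of positive definite functions associated with $\pi$. This gives $\lambda_{G/M} \prec \pi$. Since the subspaces $\ell^2(G/M)$ have dense union in $L^2(G)$, it will follow that $\lambda_G \prec \pi$, as required.

Fix $\varepsilon > 0$ and a compact set $C \supseteq M$ with $C = MCM$. Choose an admissible set $V \supseteq \Sigma(C)$, so large that $L = L_V$ is contained in $M$ and fixes a unit vector $\xi$ of $\pi$. Write $C \setminus L = g_1L \cup \dots \cup g_mL$. By Proposition~\ref{prop:frontier}(iv), there are distinct frontier walls $w_1, \dots, w_n$ such that each $g_l$ displaces one of the sets $U_{w_j}$.

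Put $\delta = \varepsilon/[M:L]$, and choose $\mu$ on $N_S(A)$ with $\|\lambda_S(\mu)\| < \delta$. As before, let $d = r_{w_1}(s_1)\cdots r_{w_n}(s_n)$, where the $s_j$ are independent with law $\mu$. Define
$$\varphi(g) = \E\,\langle \pi(dgd^{-1})\xi, \xi\rangle = \E\,\langle \pi(g)\pi(d^{-1})\xi, \pi(d^{-1})\xi\rangle.$$
By Proposition~\ref{prop:frontier}(iii), the vectors $\pi(d^{-1})\xi$ are fixed by $L$. So $\varphi$ is $L$-bi-invariant and equals $1$ on $L$.

Given $l$, let $w = w_j$ be such that $g_l$ displaces $U_w$, and write $d = r_w(s_j)d'$. By Proposition~\ref{prop:frontier}(ii), the element $d'$ stabilizes $U_w$, so $d'g_ld'^{-1}$ displaces $U_w$ too. Applying Lemma~\ref{lem:average} for each value of $d'$, we get
$$|\varphi(g_l)| \leq \big\|\E\,\lambda_G(dg_ld^{-1})\big\| < \delta.$$
Thus $|\varphi - 1_L| < \delta$ on $C$.

Now let
$$\psi(g) = [M:L]\iint \varphi(kgk')\,dp_M(k)\,dp_M(k').$$
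This is a positive linear combination of the positive definite functions of the vectors $\pi(p_M)\pi(d^{-1})\xi$. The same operation applied to $1_L$ in place of $\varphi$ yields $1_M$. Since $C = MCM$, we conclude that $|\psi - 1_M| \leq [M:L]\delta = \varepsilon$ on $C$.
\end{proof}

\subsection{A proper ideal}

In this subsection, $B$ and $\chi$ are as in Theorem~\ref{thm:C}(iv). We define
$$H = \{h \in G \mid hc_0 = c_0 \text{ and } \rho(h,w) \in B \text{ for every wall } w\}$$
and, for $h \in H$,
$$\tilde\chi(h) = \prod_w \chi(\rho(h,w)).$$
Almost all factors equal $1$, because $\chi$ is trivial on $A$. By \eqref{eq:cocycle}, the set $H$ is a subgroup and $\tilde\chi$ is a character of $H$. Since $K \leq \ker \tilde\chi$, the group $H$ is open and $\tilde\chi$ is continuous.

\begin{lem}\label{lem:H-amenable}
The group $H$ is a directed union of compact open subgroups. In particular it is amenable.
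\end{lem}
\begin{proof}
Let $\Phi \subseteq H$ be finite. The elements $\rho(h,w)$ with $h \in \Phi$ lie, together with $A$, in a finite subgroup $R \leq B$. By Lemma~\ref{lem:compact}, there is a finite set $\Sigma$ of walls that contains $\Sigma(\Phi)$ and is invariant under $\cU(R)_{c_0}$. Then
$$M = \{g \in \cU(R)_{c_0} \mid \Sigma(g) \subseteq \Sigma\}$$
is a subgroup of $H$ containing $K$ and $\Phi$. The elements of $M$ that stabilize each $w \in \Sigma$ and have linear part $1$ there form a subgroup of finite index in $M$, and they lie in $K$. So $M$ is compact, and so is $\langle K, \Phi\rangle$.
\end{proof}

Let $\Pi = \Ind_H^G \tilde\chi$. By Lemma~\ref{lem:H-amenable} we have $\tilde\chi \prec \lambda_H$, and hence $\Pi \prec \lambda_G$. Let $e$ be a unit vector supported on the trivial coset, so that $\Pi(h)e = \tilde\chi(h)e$ for $h \in H$, and put $e_x = \Pi(x)e$. As $x$ runs over representatives of $G/H$, these vectors form an orthonormal basis.

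We say that a wall $w$ is \textbf{marked} by $x \in G$ if $\rho(x,x^{-1}w) \notin B$. Each $x$ marks finitely many walls. We say that $x$ is \textbf{aligned} if every wall marked by $x$ separates $c_0$ from $xc_0$.

\begin{prop}\label{prop:aligned}
If $x$ is not aligned, then $\Pi(p_K)e_x = 0$.
\end{prop}
\begin{proof}
Among the walls marked by $x$ that do not separate $c_0$ from $xc_0$, choose $w$ such that $U_w$ is minimal for inclusion. Let us say that a wall $w'$ is \emph{behind} $w$ if $\cT_{w'}$ lies in a wing $z \neq y_w$ of $w$. In that case, Lemma~\ref{lem:walls}(ii) shows that $y_w \subseteq y_{w'}$ and $U_{w'} \subseteq z \subsetneq U_w$. Since $xc_0 \in y_w$, the wall $w'$ does not separate $c_0$ from $xc_0$. By the choice of $w$, we conclude that \emph{no wall behind $w$ is marked by $x$}.

Let $s = \rho(x,x^{-1}w) \notin B$. By hypothesis, there is $a \in A$ with $s^{-1}as \in B$ and $\chi(s^{-1}as) \neq 1$. The rotation $r = r_w(a)$ belongs to $K$ and fixes $xc_0$. It permutes the walls behind $w$. Any other wall distinct from $w$ has a panel in $y_w$, by Lemma~\ref{lem:walls}, and is therefore stabilized by $r$.

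Let $k = x^{-1}rx$. Then $kc_0 = c_0$, and \eqref{eq:cocycle} gives
$$\rho(k,u) = \rho(x,ku)^{-1}\,\rho(r,xu)\,\rho(x,u)$$
for every wall $u$. Let $\mathcal W$ be the set of walls $u$ such that $xu$ is behind $w$; it is invariant under $k$. We have
$$\rho(k,u) = \begin{cases}
s^{-1}as & \text{if } xu = w,\\
\rho(x,ku)^{-1}\rho(x,u) & \text{if } u \in \mathcal W,\\
1 & \text{otherwise.}
\end{cases}$$
For $u \in \mathcal W$, the wall $xu$ is not marked, which means that $\rho(x,u) \in B$. Hence $k \in H$. Moreover $\chi(\rho(x,u)) = 1$ for almost all $u \in \mathcal W$, and $k$ permutes $\mathcal W$. So the factors of $\tilde\chi(k)$ indexed by $\mathcal W$ cancel, leaving $\tilde\chi(k) = \chi(s^{-1}as) \neq 1$.

Now $\Pi(r)e_x = \Pi(x)\Pi(k)e = \tilde\chi(k)e_x$. Since $\Pi(p_K)\Pi(r) = \Pi(p_K)$, this forces $\Pi(p_K)e_x = 0$.
\end{proof}

\begin{thm}\label{thm:notCsimple}
Under the hypothesis of Theorem~\ref{thm:C}(iv), there is $g \in G$ such that $\Pi(p_K)\Pi(g)\Pi(p_K) = 0$. Consequently, $G$ is not $C^*$-simple.
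\end{thm}
\begin{proof}
Let $w_1$ and $w_2$ be walls through $c_0$ whose types are distinct and not adjacent. By Lemma~\ref{lem:walls}(ii), the sets $U_{w_1}$ and $U_{w_2}$ are disjoint. Choose $s \in S \setminus B$ and put
$$g = r_{w_1}(s)\,r_{w_2}(s).$$
By (W3), for $j = 1,2$ the element $g$ stabilizes $w_j$ and $U_{w_j}$, and $\rho(g,w_j) = s$.

We claim that if $x$ is aligned, then $gx$ is not. Choose $j$ such that $xc_0 \notin U_{w_j}$. Then $w_j$ is not marked by $x$, so $b = \rho(x,x^{-1}w_j)$ lies in $B$. Since $(gx)^{-1}w_j = x^{-1}w_j$, we get
$$\rho(gx,(gx)^{-1}w_j) = sb \notin B.$$
Thus $w_j$ is marked by $gx$. But $gxc_0 \notin U_{w_j}$, so $w_j$ does not separate $c_0$ from $gxc_0$. This proves the claim.

By Proposition~\ref{prop:aligned}, the range of the projection $\Pi(p_K)$ lies in the closed span of the vectors $e_x$ with $x$ aligned. For such $x$, the claim and the same proposition give $\Pi(p_K)\Pi(g)e_x = \Pi(p_K)e_{gx} = 0$. This proves the first assertion.

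The measure $p_K * \delta_g * p_K$ is given by a non-zero function in $C_c(G)$, so it defines a non-zero element of $C^*_r(G)$. That element lies in the kernel of the non-zero representation $\Pi$ of $C^*_r(G)$.
\end{proof}

Theorem~\ref{thm:C} is the combination of Proposition~\ref{prop:topology} with Theorems~\ref{thm:simple}, \ref{thm:free}, \ref{thm:Csimple} and~\ref{thm:notCsimple}.

\section{Examples}

\subsection{Lamplighter local actions}

Let $\Lambda$ be a finitely generated, perfect, non-amenable group containing an element $t$ of infinite order, for instance $\SL_3(\Z)$. Let $E$ be the augmentation ideal of the group ring $\mathbf F_2[\Lambda]$, with $\Lambda$ acting by left multiplication. We put
$$S_\Lambda = E \rtimes \Lambda \qquad \text{and} \qquad A_\Lambda = \{0, 1+t\} \leq E.$$

\begin{lem}\label{lem:lamplighter}
The group $S_\Lambda$ is finitely generated, perfect and non-amenable, and its centre is trivial. The locally finite subgroup $E$ has a character $\chi$ that is trivial on $A_\Lambda$ and non-trivial on $s^{-1}A_\Lambda s \leq E$ for every $s \in S_\Lambda \setminus E$.
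\end{lem}
\begin{proof}
The module $E$ is generated by the elements $1+\gamma$, where $\gamma$ runs over a finite generating set of $\Lambda$. Its module of coinvariants is $E/E^2 \cong \Lambda^{\mathrm{ab}} \otimes \mathbf F_2 = 0$. So $S_\Lambda$ is finitely generated and perfect. It is non-amenable because it contains $\Lambda$. Since $\Lambda$ is infinite, it acts faithfully on $E$ and fixes no non-zero element, so the centre of $S_\Lambda$ is trivial.

As $t$ has infinite order, there is a function $f \colon \Lambda \to \{\pm 1\}$ with
$$f(1) = f(t) \qquad \text{and} \qquad f(\gamma) = -f(\gamma t) \ \text{ for all } \gamma \neq 1.$$
Indeed, these conditions can be solved separately on each coset $\gamma\langle t\rangle$. For $\eta \in E$, let $\chi(\eta)$ be the product of the values of $f$ on the support of $\eta$. This is a character, and $\chi(1+t) = 1$. If $s \notin E$, then conjugation by $s^{-1}$ sends $1+t$ to $\gamma + \gamma t$ for some $\gamma \neq 1$, and $\chi(\gamma+\gamma t) = -1$.
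\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $X = S_\Lambda$. Since its centre is trivial, we may identify $S = S_\Lambda$ with the group of inner automorphisms of $X$. The elements $x^{-1}s(x)$ are then the commutators, and they generate $X$. By Lemma~\ref{lem:lamplighter}, the hypotheses of Theorem~\ref{thm:C}(i), (ii) and (iv) hold with $A = A_\Lambda$ and $B = E$. So $G_\Gamma(X,A,S)$ has the required properties.
\end{proof}

\subsection{Linear local actions}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $X = \Z^4$, $S = \SL_4(\Z)$ and $A = \{\pm 1\}$. The group $S$ is finitely generated, perfect and non-amenable, and it centralizes $A$. Each standard basis vector has the form $s(x) - x$ with $s$ an elementary matrix. So $G_\Gamma(X,A,S)$ is abstractly simple and $C^*$-simple, by Theorem~\ref{thm:C}(i) and (iii). By Lemma~\ref{lem:compact}, its open subgroup $\cU(A)$ contains $G_\Gamma(\Z^4)$ as a cocompact lattice.
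\end{proof}

\subsection{Discrete subgroups}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By a theorem of Hall \cite{Hal74}, the given group embeds in a finitely generated non-abelian simple group $\Delta$. Let $\Lambda = \Delta \times \SL_3(\Z)$. The group constructed from $\Lambda$ in the proof of Theorem~\ref{thm:A} contains $G_\Gamma(S_\Lambda)$, and hence $\Delta$, as a discrete subgroup.

For the second assertion, let $X = S = S_\Lambda \times S_\Lambda$, with $S$ acting on $X$ by conjugation, and let $A = A_\Lambda \times \{1\}$. The normalizer of $A$ contains the non-amenable group $\{1\} \times S_\Lambda$. So Theorem~\ref{thm:C}(i) and (iii) apply to $G_\Gamma(X,A,S)$, which again contains $\Delta$ as a discrete subgroup.
\end{proof}

\begin{remark}
In the last proof, replace $A$ by $A_\Lambda \times A_\Lambda$ and leave $X$ and $S$ unchanged. Then Theorem~\ref{thm:C}(iv) applies, with $B = E \times E$ and the character $\chi \otimes \chi$. Thus doubling the order of $A$ destroys $C^*$-simplicity, while the group stays simple and the boundary action stays free.
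\end{remark}

\end{document}
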